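\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\overline{\mathbb F}_p}
\newcommand{\A}{\mathbb A}
\newcommand{\ol}{\overline}
\newcommand{\sur}{\twoheadrightarrow}
\newcommand{\hh}{\operatorname{ht}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\bI}{\mathbf I}
\newcommand{\bK}{\mathbf K}
\newcommand{\cK}{\mathcal K}

\title[Murthy's conjecture on complete intersections]
{Murthy's conjecture on complete intersections:\\ counterexamples and a sharp bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

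\begin{document}

\begin{abstract}
Let $I$ be an ideal of a polynomial ring $A$ over a field $k$, and let
$n=\mu(I/I^2)$. For $k=\F$ we prove that $\mu(I)=n$ whenever
$n\geq \dim(A/I)$, improving the bounds of Mohan Kumar and Das. This is best
possible: over every field and for every $n\geq 3$, we construct a smooth
subscheme of $\A^{2n+1}$ of codimension $n$ which has trivial conormal bundle
and is not a complete intersection. Murthy's conjecture is therefore false
over every field. We also extend Das's bound to all algebraically closed
fields, and show that Mohan Kumar's bound is sharp over $\mathbb R$.
Applications are given to embeddings of affine spaces and to the splitting of
projective modules.
\end{abstract}

\maketitle

\section{Introduction}
The main subject of this article is the number of generators of an ideal in a
polynomial ring. We describe the results on this question first, and then two
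applications.

\medskip
\noindent
{\bf 1. The conjecture and its range of validity:}
We write $\mu(M)$ for the least number of generators of a module $M$. The
following conjecture originates in \cite{mu1}.

\begin{conjecture}[Murthy]\label{conj}
If $I$ is an ideal of $A=k[X_1,\dots,X_d]$, where $k$ is a field, and
$\hh(I)=\mu(I/I^2)=n$, then $\mu(I)=n$.
\end{conjecture}

It is often stated without the condition on the height, and the case $n\leq 2$
is classical. Proofs over large classes of infinite fields appeared in 2016
but were withdrawn; see \cite{fa,m3}. To our knowledge, the best general
results so far are the following.

\begin{theorem}\label{known}
Let $I\subset A=k[X_1,\dots,X_d]$ be a proper ideal and $n=\mu(I/I^2)$. Then
$\mu(I)=n$ if $n\geq\dim(A/I)+2$ {\rm(Mohan Kumar \cite{mk2})}, or if $k=\F$
and $n\geq \dim(A/I)+1$ {\rm(Das \cite[1.3]{das})}.
\end{theorem}

We improve Das's theorem in two directions (see Section \ref{positive}). There
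is no assumption on the characteristic, the height of $I$, or the
singularities of $A/I$.

\begin{theorem}\label{main}
Let $I\subset A=k[X_1,\dots,X_d]$ be a proper ideal and $n=\mu(I/I^2)$. Then
$\mu(I)=n$ in each of the following cases:
\begin{enumerate}
\item $k=\F$ and $n\geq\dim(A/I)$;
\item $k$ is algebraically closed and $n\geq\dim(A/I)+1$.
\end{enumerate}
\end{theorem}

One step beyond (1), the conjecture fails (see Section \ref{negative}).

\begin{theorem}\label{counter}
Let $k$ be any field, $n\geq 3$ and $d\geq 2n+1$. There is an ideal
$I\subset A=k[X_1,\dots,X_d]$ of height $n$ such that $A/I$ is smooth, $I/I^2$
is free of rank $n$, and $\mu(I)=n+1$. For $d\geq 2n+2$, one can take $I$
prime. If $k\subset\mathbb R$ and $n\neq 4,8$, the same assertions hold for
$d\geq 2n-1$ and $d\geq 2n$, respectively.
\end{theorem}

For instance, with $G=sx_1^4+s^2x_2^4+s^3x_3^4$, the ideal
$$(x_1,x_2,x_3)\cap(1-yG(1+G),\,t_2,\,t_3)\subset k[x_1,x_2,x_3,s,y,t_2,t_3]$$
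needs four generators over every field. So does the ideal
$$(x_1,x_2,x_3)\cap(1-x_1^2-x_2^2-x_3^2,\,t_2,\,t_3)\subset
\mathbb R[x_1,x_2,x_3,t_2,t_3],$$
which shows that Mohan Kumar's bound cannot be lowered for general fields.
Bhatwadekar--Sridharan \cite[3.15]{brs1} had shown that a \emph{prescribed}
set of generators of $I/I^2$ need not lift, but their ideal is a complete
intersection. Together, (\ref{main}) and (\ref{counter}) give:

\begin{corollary}
Let $k=\F$ and $1\leq n\leq d$. Conjecture \ref{conj} holds for the pair
$(n,d)$ if and only if $n\leq 2$ or $d\leq 2n$.
\end{corollary}

Over the other algebraically closed fields, only $d=2n\geq 6$ is left
undecided; see (\ref{normal}) for a partial result.

\medskip
\noindent
{\bf 2. Embeddings of affine spaces:}
By (\ref{known}), a closed embedding $\A^m\subset\A^d$ is a complete
intersection if $d\geq 2m+2$, and over $\F$ if $d\geq 2m+1$. Das asks, after
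\cite[1.4]{das}, about $\A^2\subset\A^5$ over other algebraically closed
fields. We answer this and enlarge the range (see Section \ref{app1}).

\begin{theorem}\label{epi}
Let $k$ be an infinite field and let $I$ be the kernel of a surjection of
$k$-algebras $k[X_1,\dots,X_d]\sur k[Y_1,\dots,Y_m]$. Suppose that
$2d\geq 3m+4$, or that $k=\F$ and $2d\geq 3m+3$. Then $\mu(I)=d-m$.
\end{theorem}

\medskip
\noindent
{\bf 3. The splitting problem:}
Murthy's splitting conjecture for smooth affine varieties has been proved in
characteristic zero by Asok--Bachmann--Hopkins \cite{abh}. Over $\F$, Das
\cite[1.7, 6.9]{das} obtained the criterion below when $R$ is smooth and
$p\neq2$, and also when $p\geq d\geq 5$. We remove these restrictions (see
Section \ref{app2}), and thus answer \cite[Question 6.2]{das} in full.

\begin{theorem}\label{split}
Let $R$ be any affine $\F$-algebra of dimension $d\geq3$. Let $P$ be a
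projective $R$-module of rank $d-1$ with trivial determinant, and let
$\alpha:P\sur J$ be a surjection onto an ideal of height $d-1$. Then $P$ has a
free summand of rank one if and only if $\mu(J)=d-1$.
\end{theorem}

Both (\ref{main}) and (\ref{counter}) rest on one observation. If a complete
intersection $V(v_1,\dots,v_n)$ is disjoint from $V(I)$, then
$(v_1,\dots,v_n)$ is a unimodular row over $A/I$, and this row behaves like a
linking number. In the counterexamples, two components are linked by a row
which cannot be completed. For the positive results we show that, after a
reduction, the scheme residual to $V(I)$ is a complete intersection, and that
it can be removed when its row is equivalent to one of Suslin's factorial rows.

\section{Preliminary results}
Rings are commutative and Noetherian, and the empty set has dimension
$-\infty$. For a row $f\in D^n$, we denote by $(f)$ the ideal generated by its
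entries. The standard rows are $e_1,\dots,e_n$. A unimodular row is
\emph{completable} if it lies in $e_1GL_n(D)$, that is, if its kernel is free.
It is \emph{elementary} if it lies in $e_1E_n(D)$. A row of length $n$ is
\emph{factorial} if its last entry is an $(n-1)!$-th power.

We use the following classical theorems by name.
\begin{itemize}
\item (Quillen--Suslin) Projective modules over $k[X_1,\dots,X_d]$ are free
\cite{lam}.
\item (Affine Horrocks) A projective $D[T]$-module which becomes free on
inverting a monic polynomial is free \cite{lam}.
\item (Suslin) A factorial unimodular row is completable \cite{su1}.
\item (Lindel) If $D$ is regular and essentially of finite type over a field,
projective $D[T]$-modules are extended from $D$ \cite{li}.
\item (Vorst) If, moreover, $D$ is local, then $SL_n(D[T])=E_n(D[T])$ for
$n\geq3$ \cite{vo}.
\end{itemize}

The first lemma is due to Mohan Kumar \cite{mk1}; see also \cite[3.1]{das}.

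\begin{lemma}\label{nak}
Let $I=H+\fc$ be ideals of $D$ with $\fc\subset I^2$. There is $z\in\fc$ with
$(1-z)I\subset H$. Thus $I=H+(z)$, and $I'=H+(1-z)$ satisfies $I\cap I'=H$ and
$I'+\fc=D$.
\end{lemma}

The next two lemmas are standard. We state them in the form needed later.

\begin{lemma}\label{patch}
Let $I\subset D$ be an ideal, $t\in I$ and $s=1-t$. Let $\alpha:P\sur I_s$ be
a surjection from a projective $D_s$-module of rank $n$. If $\ker(\alpha_t)$
is free, then $(P,\alpha)$ extends to a projective $D$-module of rank $n$ with
a surjection onto $I$.
\end{lemma}

\begin{proof}
Over $D_{st}$ we have $(P_t,\alpha_t)\simeq(D_{st}^n,e_1)$. Patch $(P,\alpha)$
with $e_1:D_t^n\sur D_t=I_t$.
\end{proof}

\begin{lemma}\label{gp}
Let $D$ be an algebra over an infinite field $k$, let $\fc$ be an ideal, and
let $x_1,\dots,x_j\in D$. Let finitely many homomorphisms
$\theta:D\to D_\theta$ to affine $k$-algebras be given. One can choose
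$c_1,\dots,c_j\in\fc$ successively so that, for every $\theta$,
$$\dim\big(V(\theta(x_1+c_1),\dots,\theta(x_j+c_j))\setminus
V(\theta(\fc))\big)\leq\dim D_\theta-j .$$
Having chosen $c_i$, and given any $g\in\fc$, one may replace $c_i$ by
$c_i+\gamma g$ for a suitable $\gamma\in k^*$ before choosing $c_{i+1}$.
\end{lemma}

\begin{proof}
At the $i$-th step, $x_i+c_i$ has to avoid the contractions to $D$ of the
generic points of the loci obtained at the preceding step. These are finitely
many primes $\mathfrak p$, none containing $\fc$. Each set
$\{c\in\fc:x_i+c\in\mathfrak p\}$ is empty or a proper affine $k$-subspace of
$\fc$. Their union is not all of $\fc$, and it meets any line through a point
of its complement in a finite set.
\end{proof}

\begin{theorem}\label{sr}
Let $D$ be an affine algebra over an infinite field $k$, and let $n\geq3$.
Assume that $\dim D\leq n-2$, or that $k=\F$ and $\dim D\leq n-1$. Let $\fa$
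be an ideal.
\begin{enumerate}
\item Every unimodular row $h\in D^n$ is elementary. If $h\equiv e_n$ modulo
$\fa$, then $h\sigma=e_n$ for some $\sigma\in E_n(D)$ with $\sigma\equiv1$
modulo $\fa$.
\item Any $n-1$ generators of $\fa/\fa^2$ lift to generators of $\fa$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The stable range of $D$ is at most $n-1$, by Bass \cite{ba} in the first
case and by \cite[17.3]{sv} in the second. This gives the first assertion. For
the second, add multiples of $h_1^2$ to $h_2,\dots,h_n$ to make these entries
generate $D$. Add $\fa$-multiples of them to $h_1$ to get $h_1=1-h_n$. Now add
the first entry to the last, clear the other entries with the resulting $1$,
and subtract the first entry from the last. The product of these operations is
the identity modulo $\fa$.

(2) If $\dim D\leq n-2$, apply (\ref{gp}) with $\fc=\fa^2$. The remaining case
is \cite[2.4]{das}, which is based on results of Mandal--Murthy and
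Krishna--Srinivas. It is stated there for $\mu(\fa/\fa^2)=\dim D=n-1$. We
reduce to this by passing to the ideal $\fa\times(Y_1,\dots,Y_{n-1})$ of
$D\times k[Y_1,\dots,Y_{n-1}]$.
\end{proof}

\begin{remark}\label{two}
We recall why $\mu(I)=\mu(I/I^2)$ for a proper ideal $I$ of $k[X_1,\dots,X_d]$
with $\mu(I/I^2)\leq2$. If $\mu(I/I^2)\leq1$, then $I$ is zero or invertible,
hence principal. If $I=(f_1,f_2)+I^2$, then by (\ref{nak}) the row $(f_1,f_2)$
generates $I_{1-z}$ for some $z\in I$. Unimodular rows of length two are
completable, so (\ref{patch}) and the Quillen--Suslin theorem apply.
\end{remark}

\section{Counterexamples to Conjecture \ref{conj}}\label{negative}
Let $k$ be any field, let $R=k[x_1,\dots,x_n,y_1,\dots,y_j]$ with $j\geq0$, and
write $x=(x_1,\dots,x_n)$. We consider nonconstant $g\in R$ with the following
property:
\begin{itemize}
\item[$(*)$] $g\equiv1$ modulo $(x)$, the algebra $B=R/(g)$ is smooth, and the
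unimodular row $x$ is not completable over $B$.
\end{itemize}

\begin{lemma}\label{anygen}
Assume $(*)$. If $h\in R^n$ and $(h)=(x)$, then $h$ is not completable over $B$.
\end{lemma}

\begin{proof}
The entries of $h(\lambda x,\lambda y)$ generate the ideal
$\lambda\cdot(x)R[\lambda]$. Hence $H(\lambda)=\lambda^{-1}h(\lambda x,\lambda y)$
is a row over $R[\lambda]$ which generates $(x)R[\lambda]$. In particular, it
is unimodular over $B[\lambda]$. We have $H(1)=h$. The entries of $H(0)$ are
linear forms generating $(x)$, so $H(0)\in xGL_n(k)$. By Lindel's theorem, the
kernels of $H(0)$ and $H(1)$ over $B$ are isomorphic, and the first is not free.
\end{proof}

\begin{theorem}\label{link}
Assume $(*)$. Each of the following is an ideal $I$ of height $n$, with smooth
quotient, such that $I/I^2$ is free of rank $n$ and $\mu(I)=n+1$:
\begin{enumerate}
\item the ideal $(x_1,\dots,x_n)\cap(g,t_2,\dots,t_n)$ of $R[t_2,\dots,t_n]$;
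\item a suitable prime ideal of $R[t_1,\dots,t_n]$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $I_0=(x)\cap(g)=g\cdot(x)\subset R$. We first check in both cases that $I$
has height $n$ and smooth quotient, and that:
\begin{itemize}
\item[(a)] the substitution $t=0$ maps $I$ onto $I_0$;
\item[(b)] some row $\beta\in I^{\oplus n}$ gives a basis of $I/I^2$ and
satisfies $\beta|_{t=0}\equiv ge_1$ modulo $g^2$.
\end{itemize}

\emph{Case 1.} The two ideals are comaximal, and each defines a smooth complete
intersection of codimension $n$. Their intersection is their product, which
gives (a). For (b), take $\beta\equiv x$ modulo $(x)^2$ and
$\beta\equiv(g,t_2,\dots,t_n)$ modulo $(g,t_2,\dots,t_n)^2$.

\emph{Case 2.} Choose $f\in R^n$ with $f\equiv x$ modulo $(x)^2$ and
$f\equiv ge_1$ modulo $g^2$. Then $I_0=(f)+I_0^2$. By (\ref{nak}) there is
$c\in1+I_0$ with $cI_0\subset(f)$. Let $I$ be the kernel of
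$$R[t_1,\dots,t_n]\longrightarrow R_c,\qquad t_i\longmapsto f_i/c^2 .$$
Since $c(1-c)\in(f)$, the image contains $(1-c)/c$, so the map is onto. Thus
$I$ is a prime of height $n$ with smooth quotient. The element $c$ is a unit
modulo $I$, and $I_c$ is generated by the regular sequence
$\beta_i=f_i-c^2t_i$. This gives (b). The image of $I$ under $t=0$ is the
kernel of $R\to R_c/(f)=R/I_0$, which gives (a).

\smallskip
In either case, $n\leq\mu(I)\leq n+1$ by (\ref{nak}). Suppose that $I=(F)$ for
a row $F$ of length $n$. Then $F$ also gives a basis of $I/I^2$, so
$F\equiv\beta M$ modulo $I^2$ for a matrix $M$ which is invertible modulo $I$.
Set $t=0$. By (a), $F|_{t=0}=gh$ with $(h)=(x)$, and $M_0=M|_{t=0}$ is
invertible modulo $g$. By (b), $gh\equiv ge_1M_0$ modulo $g^2$. Therefore
$h\equiv e_1M_0$ modulo $g$, contradicting (\ref{anygen}).
\end{proof}

It remains to satisfy $(*)$ with few variables. The next proposition is a
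variant of Mohan Kumar's construction \cite{mk3}, in which $n-1$ is prime. The
method of proof is his.

\begin{proposition}\label{row}
Let $n\geq3$, let $\ell$ be a prime dividing $n-1$, and let $N>n$ be a power of
$\ell$. Put $G=\sum_{i=1}^ns^ix_i^N$. Then $x$ is not completable over
$k[s,x_1,\dots,x_n]_{G(1+G)}$.
\end{proposition}

\begin{proof}
We work over $F=k(s)$. In $\mathbb P^n_F$, with coordinates $x_0,\dots,x_n$,
let $H=V(x_0^N+G)$ and $H'=V(G)$.

Let $L$ be the residue field of a closed point of $H$, and let $w$ be a
normalized valuation of $L$ above the $s$-adic valuation. Two nonzero terms of
the relation $\sum_{i=0}^ns^ix_i^N=0$ have the same value. So $N$ divides
$(i-i')w(s)$ for some $0\leq i'<i\leq n$, and hence $\ell$ divides the
ramification index $w(s)$. Summing over $w$ in the fundamental equality, we get
$\ell\mid[L:F]$. It follows that every subvariety of $H$ has degree divisible
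by $\ell$. So does every subvariety of $H'$ of positive dimension, because
$H'\cap V(x_0)\subset H$.

Let $X=\mathbb P^n_F\setminus H$, $U=X\setminus H'$ and
$U'=X\setminus V(x_0)$. Then $X=U\cup U'$. By the preceding paragraph and the
localization sequence,
$$CH^*(X)/\ell=\mathbb F_\ell[\xi]/(\xi^{n+1}),\qquad \xi=c_1(\mathcal O(1)),$$
and $CH^i(X)/\ell\to CH^i(U)/\ell$ is injective for $i<n$.

Suppose that $x$ is completable on $U\cap U'=\Spec F[x_1,\dots,x_n]_{G(1+G)}$.
We can then patch $(\mathcal O_U^n,e_1)$ with $(\mathcal O_{U'}^n,x)$. We obtain
a bundle $E$ of rank $n$ on $X$, trivial on $U$, with a section whose zero
scheme is one reduced rational point. Its total Chern class modulo $\ell$ is
therefore $1+\xi^n$.

As $K_0(\mathbb P^n_F)\to K_0(X)$ is onto, we can write
$[E]=\sum_am_a[\mathcal O(a)]$, so that $1+\xi^n=\prod_a(1+a\xi)^{m_a}$. Put
$b_i=\sum_am_aa^i\in\mathbb F_\ell$. Taking logarithmic derivatives with respect
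to the derivation $\xi\,d/d\xi$ gives
$$n\xi^n=\sum_{i=1}^n(-1)^{i-1}b_i\xi^i .$$
Thus $b_i=0$ for $1\leq i<n$, while $b_n\neq0$. But $b_n=b_{n-\ell+1}$ by
Fermat's little theorem, and $1\leq n-\ell+1<n$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
By (\ref{row}), $g=1-yG(1+G)\in k[x_1,\dots,x_n,s,y]$ satisfies $(*)$. So
(\ref{link}) gives examples with $d=2n+1$ and $d=2n+2$. If $k\subset\mathbb R$
and $n\neq4,8$, then $g=1-\sum x_i^2\in k[x_1,\dots,x_n]$ satisfies $(*)$,
because the sphere $S^{n-1}$ is not parallelizable \cite{bm}. This gives
$d=2n-1$ and $d=2n$. Finally, adjoining variables preserves all the stated
properties; for $\mu(I)$, set the new variables equal to zero.
\end{proof}

\section{Factorial rows}
The aim of this section is the following result.

\begin{theorem}\label{fact}
Let $B$ be an affine algebra over an algebraically closed field $k$, and let
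$n\geq3$. Assume that $\dim B\leq n-1$, or that $k=\F$ and $\dim B\leq n$. Then
the $E_n(B)$-orbit of every unimodular row of length $n$ contains a factorial
row. In particular, every such row is completable.
\end{theorem}

When $(n-1)!$ is invertible, much of this is known. The first case goes back to
Suslin \cite{su3}. For the second, see \cite{frs} if $B$ is smooth and
\cite{dk,sh} if $n\geq4$. We also need singular threefolds and small primes. We
follow the method of \cite{su3,frs}, but over $\F$ we cut down to a surface
instead of a threefold.

We use Morel's theory of strictly $\A^1$-invariant sheaves \cite{mo2}. These
form an abelian category, are unramified, and have Gersten resolutions which
compute both Zariski and Nisnevich cohomology.

\begin{lemma}\label{coh}
Let $X=\Spec D$ be smooth and connected over an algebraically closed field $k$.
Assume that $\dim X\leq1$, or that $k=\F$ and $\dim X=2$. Then:
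\begin{enumerate}
\item $H^i(X,M)=0$ for $i\geq2$ and every strictly $\A^1$-invariant sheaf $M$;
\item $H^1(X,K_2^M)$ is divisible.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Only $i=\dim X=2$ needs proof. The group $H^2(X,M)$ is generated by the
images of the groups $H^2_z(X,M)$, for closed points $z$. By (\ref{sr})(2) with
$n=3$, the ideal of $z$ has two generators. They define a map $X\to\A^2$ which
is \'etale at $z$ and whose fibre over $0$ is $z$. By Nisnevich excision,
$H^2_0(\A^2,M)\simeq H^2_z(X,M)$. So $H^2_z(X,M)\to H^2(X,M)$ factors through
$H^2(\A^2,M)=0$.

(2) Let $\ell$ be a prime. Applying (1) to the $\ell$-torsion of $K_2^M$ shows
that $H^1(X,K_2^M)\to H^1(X,\ell K_2^M)$ is onto. It is thus enough to prove
that $H^1(X,K_2^M/\ell)=0$.

Let $\ell\neq\operatorname{char}k$. By the Merkurjev--Suslin theorem \cite{ms},
this group is $H^1(X,\mathcal H^2(\mu_\ell^{\otimes2}))$. In the Bloch--Ogus
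spectral sequence \cite{bo} no differential enters or leaves this term. It is
therefore a subquotient of $H^3_{\rm et}(X,\mu_\ell^{\otimes2})$, which is zero
because $X$ is affine of dimension at most $2$.

Let $\ell=p=\operatorname{char}k$. Then $K_2^M/p=\Omega^2_{\log}$ by
\cite{bk,gs}, so we may assume that $\dim X=2$. Zariski $H^1$ injects into
\'etale $H^1$. If $\mathcal C$ is the Cartier operator, the exact sequence of
\'etale sheaves
$$0\to\Omega^2_{\log}\to\Omega^2\xrightarrow{1-\mathcal C}\Omega^2\to0$$
identifies $H^1_{\rm et}(X,\Omega^2_{\log})$ with the cokernel of
$1-\mathcal C$ on $\Omega^2(X)$. Fix a normal projective compactification of
$X$. The forms with poles of order at most $j$ along its boundary divisors make
up a finite-dimensional space. This space is stable under $\mathcal C$, since
$\mathcal C(t^{-j}\omega)=t^{-j}\mathcal C(t^{(p-1)j}\omega)$. For any
$p^{-1}$-linear operator $\mathcal C$ on a finite-dimensional space over an
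algebraically closed field, $1-\mathcal C$ is onto. Hence the cokernel is zero.
\end{proof}

\begin{lemma}\label{pairs}
Let $D$ be as in (\ref{coh}) and let $r\geq1$. Every unimodular row of length
two over $D$ can be joined to a row of the form $(a,b^r)$ by a chain of
homotopies, that is, of unimodular rows over $D[T]$.
\end{lemma}

\begin{proof}
Let $V=\A^2\setminus0$. By \cite[\S4.2]{ahw}, the set of homotopy classes of
such rows is $[X,V]_{\A^1}$. The space $V$ is $\A^1$-equivalent to the group
$SL_2$, so its Postnikov tower is principal. It is $\A^1$-connected, with
$\pi_1^{\A^1}=K_2^{MW}$ and strictly $\A^1$-invariant higher homotopy sheaves
\cite{mo2}. By (\ref{coh})(1), obstruction theory gives
$[X,V]_{\A^1}\simeq H^1(X,K_2^{MW})$.

Over a field $F$, the kernel of $K_2^{MW}(F)\sur K_2^M(F)$ is a quotient of the
third Witt $K$-group of $F$, which is $I^3(F)$ (see \cite{mo1}, and
\cite[3.1]{ca} in characteristic $2$). The function fields of \'etale
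$X$-schemes are $C_2$-fields. Their three-fold Pfister forms are isotropic, so
$I^3=0$ for them. Consequently
$$[X,V]_{\A^1}\simeq H^1(X,K_2^M),$$
and the bijection is $\rho\mapsto\rho^*\zeta$ for a fixed class
$\zeta\in H^1(V,K_2^M)$.

The group $H^1(V,K_2^M)=H^2_0(\A^2,K_2^M)=\mathbb Z$ is the group of cycles
supported at the origin. The flat map $(a,b)\mapsto(a,b^r)$ acts on it as
multiplication by $r$. So the class of $(a,b^r)$ is $r$ times that of $(a,b)$,
and we conclude by (\ref{coh})(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{fact}]
Let $v$ be a unimodular row. Suppose that $v$ is congruent to a factorial row
$v'$ modulo the nilradical. Then $v=v'M$ with $M\equiv1$ modulo the nilradical.
Such an $M$ lies in $\operatorname{diag}(\det M,1,\dots,1)E_n(B)$, so the orbit
of $v$ contains a factorial row. We may therefore assume that $B$ is reduced.

Let $\fa$ be the ideal of the singular locus. By (\ref{sr})(1) for $B/\fa$, we
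may assume that $v\equiv e_1$ modulo $\fa$. Then
$U=\Spec B\setminus V(v_{n-1},v_n)$ is smooth. Let $W$ be the $k$-span of
$v_{n-1}$, $v_n$ and their products with a finite set of algebra generators of
$B$. It maps onto $B/\mathfrak m^2$ for every closed point $\mathfrak m$ of
$U$. Add general elements of $W$ to $v_1,\dots,v_{n-2}$. Their common zeros lie
in $U$, as $v$ is unimodular. The dimension count of Bertini's theorem then
shows that $D=B/(v_1,\dots,v_{n-2})$ is zero or smooth of dimension at most
$\dim B-n+2$. We still have $v_1\equiv1$ modulo $\fa$.

Apply (\ref{pairs}), with $r=(n-1)!$, to $(v_{n-1},v_n)$ on each component of
$\Spec D$. Lifting the homotopies, we join $v$ to a factorial row by elementary
operations and by unimodular rows over $B[T]$ of the form
$$w(T)=(v_1,\dots,v_{n-2},a(T),b(T)).$$
Such a row is elementary over $B_{\mathfrak m}[T]$ for every maximal ideal
$\mathfrak m$. This is clear if $v_1\notin\mathfrak m$. Otherwise
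$B_{\mathfrak m}$ is regular, and the theorems of Lindel and Vorst apply. By the
local-global principle for elementary orbits \cite[Chapter VI, \S2]{lam}, the
rows $w(0)$ and $w(1)$ lie in the same $E_n(B)$-orbit.
\end{proof}

\section{Addition, subtraction and homotopy for monic rows}\label{addsub}
The statements of this section are modeled on the addition and subtraction
principles of \cite{mrs,brs2} and on Mandal's homotopy theorem \cite{m2}. The
difference is that every set of generators has to contain a monic polynomial.
To keep track of this we use row operations in place of patching.

Throughout the section, $k$ is infinite and $n\geq3$. Put
$$\nu=n-2\ \text{ if }k=\F,\qquad \nu=n-3\ \text{ otherwise}.$$
Thus (\ref{sr}) applies to affine algebras of dimension at most $\nu+1$. We fix
an affine $k$-algebra $S\neq0$ with $\dim S\leq n+\nu-1$, and put $C=S[T]$. An
ideal $K\subset C$ is \emph{small} if $\dim C/K\leq\nu$. From now on,
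\emph{monic} means having leading coefficient in $k^*$, and a row is
\emph{monic} if one of its entries is. Note that if $\fc\subset C$ contains a
monic polynomial, then the $c_i$ in (\ref{gp}) can be taken monic of arbitrarily
large degree.

\begin{definition}
An \emph{oriented ideal} $\bI$ is an ideal $I\subset C$ containing a monic
polynomial, together with an $E_n(C/I)$-orbit of rows of $n$ generators of
$I/I^2$. A monic row $f\in C^n$ defines an oriented ideal $[f]$, with underlying
ideal $(f)$. Oriented ideals of this form are called \emph{global}; the unit
ideal $[e_1]$ is one of them. If $I+K=C$, we write $\bI+\bK$ for $I\cap K$ with
the orientation given by the Chinese Remainder Theorem. The notation $\bI+\bK$
always implies comaximality.
\end{definition}

\begin{lemma}\label{lift}
Let $f$ be a monic row and let $\fc\subset C$ be an ideal containing a monic
polynomial. Every element of $E_n(C/\fc)$ has a lift $\sigma\in E_n(C)$ such
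that all entries of $f\sigma$ are monic, of degree as large as we wish. We have
$[f\sigma]=[f]$.
\end{lemma}

\begin{proof}
Every residue class modulo $\fc$ contains monic polynomials of arbitrarily large
degree. Adding such a multiple of a monic entry to another entry makes the
latter monic of large degree. Using multipliers from $\fc$, first make all
entries monic of large degree. Then lift the given elementary operations, one at
a time, in the same way.
\end{proof}

\begin{lemma}\label{straight}
Let $D$ be a $k$-algebra, $u\in D^n$, $K=(u)$ and $L=(u_1,\dots,u_{n-1})$.
Assume that $D/L$ is affine of dimension at most $\nu+1$. Let $f\in D^n$ satisfy
$f\equiv u$ modulo $K^2$ and $(f)+L=K$. Then there is $\sigma\in E_n(D)$ with
$(f\sigma)_i\equiv u_i$ modulo $L^2$ for $i<n$.
\end{lemma}

\begin{proof}
Write $f=uM$ with $M\equiv1$ modulo $K$, and let $h$ be the last row of $M$.
Then $f\equiv u_nh$ modulo $L$. Hence $(h)+L$ contains $K$, and as
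$h_n\equiv1$ modulo $K$, the row $h$ is unimodular modulo $L$. By (\ref{sr})(1)
there is $\tau\in E_n(D)$ with $\tau\equiv1$ modulo $K$ and $h\tau\equiv e_n$
modulo $L$. Replace $f,M$ by $f\tau,M\tau$. Now $f_n\equiv u_n$ modulo $L$, and
for $i<n$ we have $f_i-u_i\in LK=L^2+u_nL$. Write $f_i\equiv u_i+l_iu_n$ modulo
$L^2$ with $l_i\in L$, and subtract $l_if_n$ from $f_i$.
\end{proof}

\begin{theorem}[Addition and subtraction]\label{as}
Let $\bI$ be an oriented ideal. Let $u$ be a monic row such that $(u)$ is small
and $u$ is an elementary unimodular row modulo $I$. Then $\bI$ is global if and
only if $\bI+[u]$ is global.
\end{theorem}

\begin{proof}
By (\ref{lift}) we may assume that $u\equiv e_1$ modulo $I$ and that all entries
of $u$ are monic. Apply (\ref{gp}) to $u_1,\dots,u_{n-1}$ with $\fc=(u_n)$,
keeping the entries monic. As $(u)$ is small, $L=(u_1,\dots,u_{n-1})$ then
satisfies $\dim C/L\leq\nu+1$. Also $L+I=C$, since $u_n\in I$.

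For $b\in C$ put $u(b)=(u_1,\dots,u_{n-1},b)$. We show that if $\bI+[u(b)]$ is
global, then so is $\bI+[u(b')]$ for any $b'$. The theorem is the case
$\{b,b'\}=\{1,u_n\}$.

Let $\bI+[u(b)]=[f]$ and $K=L+(b)$. By (\ref{lift}) we may assume that
$f\equiv u(b)$ modulo $K^2$. We have $(f)+L=IK+L=K$. Apply (\ref{straight}), and
then (\ref{lift}) with $\fc=L^2$. We may thus assume instead that $f_1$ is monic
and $f_i\equiv u_i$ modulo $L^2$ for $i<n$. By (\ref{nak}),
$$(f_1,\dots,f_{n-1})=L\cap L',\qquad L+L'=C .$$
We claim that $L'+(f_n)=I$. At primes containing $L$, both sides are the unit
ideal. At the other primes, both agree with $(f)$.

Choose $f_n'$ congruent to $b'$ modulo $L^2$ and to $f_n$ modulo $L'I^2$. The
monic row $f'=(f_1,\dots,f_{n-1},f_n')$ generates $(L+(b'))\cap I$. It is
congruent to $u(b')$ modulo $L^2$ and to $f$ modulo $I^2$. Hence
$[f']=\bI+[u(b')]$.
\end{proof}

By (\ref{sr})(1), the following is a special case.

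\begin{corollary}\label{small}
Let $\bI$ and $\bK$ be small and comaximal, with $\bK$ global. Then $\bI$ is
global if and only if $\bI+\bK$ is global.
\end{corollary}

\begin{theorem}[Homotopy]\label{hom}
Let $\cK\subset C[\lambda]$ be an ideal such that $C[\lambda]/\cK$ is finite
over $S$ and has dimension at most $\nu+1$. Let $\cK=(F)+\cK^2$, where $F$ has
length $n$. For $a\in C$, let $\bK(a)$ be the oriented ideal obtained from
$(\cK,F)$ by setting $\lambda=a$. If $\bK(a_0)$ and $\bK(a_1)$ are small and the
first is global, then so is the second.
\end{theorem}

\begin{proof}
The ideal $N=\cK\cap C$ contains a monic polynomial, and $\dim C/N\leq\nu+1$. We
are free to change $F$ modulo $\cK^2$. As $\cK$ contains a polynomial monic in
$\lambda$, we may assume that $F_1$ is monic in $\lambda$, of positive degree.
The ring $C[\lambda]/(N^2,F_1)$ then has dimension at most $\nu+1$. By
(\ref{sr})(2) we can change $F_2,\dots,F_n$ so that
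\begin{equation}\label{eq}
\cK=(F)+N^2C[\lambda].
\end{equation}

Next apply (\ref{gp}) to the elements $F_i(0)\in C$, with $\fc=N^2$, and add the
resulting $c_i$ to $F_i$. This preserves \eqref{eq}, and gives
$\dim\big(V(F(0))\setminus V(N)\big)\leq\nu$. In doing so we choose $c_2$ as
follows. Let $\chi$ be the characteristic polynomial of $-F_2$ on the free
$C$-module $C[\lambda]/(F_1+c_1)$, and take $c_2$ monic of so large a degree
that $\chi(c_2)$ is monic in $T$. By the Cayley--Hamilton theorem,
$\chi(c_2)\in(F_1+c_1,F_2+c_2)$. So for the new row $F$, the ideal $(F)\cap C$
contains a monic polynomial.

By \eqref{eq} and (\ref{nak}), $(F)=\cK\cap\cK'$ with
$\cK'+NC[\lambda]=C[\lambda]$. Put $N'=\cK'\cap C$. It contains a monic
polynomial. Since $C[\lambda]/\cK'$ is integral over $C/N'$, we have $N+N'=C$.
Let $\bK'$ be obtained from $(\cK',F)$ by setting $\lambda=0$. Its support lies
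in $V(F(0))\setminus V(N)$, so it is small.

For $i=0,1$, choose a monic $b_i\in C$ of large degree with $b_i\equiv a_i$
modulo $N^2$ and $b_i\equiv0$ modulo $N'^2$. Then $F_1(b_i)$ is monic. As
$N\subset\cK$ and $N'\subset\cK'$, the congruences give
$$[F(b_i)]=\bK(a_i)+\bK'\qquad(i=0,1).$$
By (\ref{small}), the case $i=0$ shows that $\bK'$ is global, and then the case
$i=1$ shows that $\bK(a_1)$ is global.
\end{proof}

\begin{proposition}\label{exchange}
Let $v$ be a monic row such that $K=(v)$ is small and $\bI+[v]$ is global.
Assume that the $E_n(C/I)$-orbit of $v$ contains a factorial row. Then
$\bI+[v']$ is global for some factorial row $v'\in C^n$ with monic first entry.
\end{proposition}

\begin{proof}
Put $r=(n-1)!$. By (\ref{lift}) we may assume that all entries of $v$ are monic
and that $v_n\equiv w^r$ modulo $I$ for some $w$. The changes of $v$ made below
keep the entries monic.

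Using (\ref{gp}), add multiples of $v_n$ to the other entries so that
$L=(v_1,\dots,v_{n-1})$ satisfies $\dim C/L\leq\nu+1$. Change $w$ modulo $I$ so
that $w\equiv1$ modulo $K$. Then $K'=L+(w^r)$ is comaximal with $I$ and with
$K$. By (\ref{gp}) for $\fc=IK$ and $C\to C/L$, we may also assume that $K'$ is
small. Put $\delta=w^r-v_n\in I$.

Now add multiples of $v_1$ to the other entries so that $L_1=(v_2,\dots,v_n)$
satisfies $\dim C/L_1\leq\nu+1$. This does not change $L$, $K$ or $K'$, and
$v_n+\delta\equiv w^r$ modulo $v_1$. Put $v'=(v_1,\dots,v_{n-1},w^r)$, so that
$(v')=K'$.

Since $(v_1)+L_1+I=C$, there is $b$ with $b\equiv1$ modulo $v_1$ and
$bv_1\equiv1$ modulo $L_1+I$. The ideal $K''=L_1+(b)$ is comaximal with $v_1I$,
hence with $I$, $K$ and $K'$. By (\ref{gp}) for $\fc=v_1I$ and $C\to C/L_1$, we
may assume that it is small. Consider the rows
$$u=(bv_1,v_2,\dots,v_{n-1},v_n),\qquad
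u'=(bv_1,v_2,\dots,v_{n-1},v_n+b^2\delta).$$
Both have the monic entry $v_2$, and both are elementary modulo $I$. They
generate $K\cap K''$ and $K'\cap K''$, respectively. They are congruent modulo
$K''^2$, so they induce the same orientation $\bK''$ of $K''$. Moreover,
$bv_1\equiv v_1$ modulo $v_1^2$ and $v_n+b^2\delta\equiv w^r$ modulo $v_1$.
Hence
$$[u]=[v]+\bK'',\qquad[u']=[v']+\bK''.$$
By (\ref{sr})(1), $u'$ is elementary modulo $I\cap K$, and $u$ is elementary
modulo $I\cap K'$. Addition (\ref{as}) shows that
$$\bI+[v]+[u']=\bI+[v']+[u]$$
is global. Subtraction (\ref{as}) now shows that $\bI+[v']$ is global.
\end{proof}

\section{Positive results on Conjecture \ref{conj}}\label{positive}
The next theorem reduces the conjecture, in about twice Mohan Kumar's range, to
a question on unimodular rows over $A/I$. The passage to $A/J^2A$ and the last
patching in its proof come from \cite{mk2,m1}. Factorial rows were used to
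generate ideals by Boraty\'nski \cite{bor} and Murthy \cite{mu2}.

\begin{theorem}\label{red}
Let $k$ be an infinite field and $n\geq3$. Let $I\subset A=k[X_1,\dots,X_d]$ be
a proper ideal with $\hh(I)\geq2$ and $\mu(I/I^2)\leq n$. Assume that:
\begin{enumerate}
\item $\dim(A/I)\leq2n-4$, or $k=\F$ and $\dim(A/I)\leq2n-3$;
\item every $E_n(A/I)$-orbit of unimodular rows contains a factorial row.
\end{enumerate}
Then $\mu(I)\leq n$.
\end{theorem}

\begin{proof}
\emph{Step 1. Choice of coordinates and of a residual ideal.}
The leading forms of the elements of $I$ generate an ideal of the same height as
$I$. So there are $g_1,g_2\in I$ with coprime leading forms. A general line in
$\mathbb P^{d-1}$ misses their common zeros. After a general linear change of
coordinates, we may assume that the leading form of $g_1$ does not vanish on the
$X_d$-axis away from $0$, and that for each $i<d$ the two leading forms have no
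common zero over $\ol k$, other than $0$, in the $(X_i,X_d)$-plane.

Put $T=X_d$, $R=k[X_1,\dots,X_{d-1}]$, $J=I\cap R$, $S=R/J^2$ and $C=S[T]$. A
bar denotes the image in $C$. As $g_1$ is monic in $T$, we have
$\dim S=\dim(A/I)\leq n+\nu-1$, and Section \ref{addsub} applies. Since
$J^2A\subset I^2$, we have $C/\ol I=A/I$ and $\ol I/\ol I^2=I/I^2$.

Define $\phi_i:A\to C$ for $0\leq i<d$, and $\psi_i:A\to C[\lambda]$ for
$1\leq i<d$, by
\begin{align*}
\phi_i(X_1,\dots,X_d)&=(\ol X_1,\dots,\ol X_i,0,\dots,0,T),\\
\psi_i(X_1,\dots,X_d)&=(\ol X_1,\dots,\ol X_{i-1},\lambda,0,\dots,0,T).
\end{align*}
Write $I=(f)+I^2$ with $f\in A^n$. Modify $f$ by (\ref{gp}), with $\fc=I^2$, for
the maps $\phi_i$, $\psi_i$ and $A\to A/(X_1,\dots,X_{d-1})=k[T]$. At the first
two steps, add nonzero scalar multiples of high powers of $g_1$ and $g_2$. Up to
scalars, the leading forms of $f_1,f_2$ are then powers of those of $g_1,g_2$.
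Therefore $f_1$ is monic in $T$, and $A/(f_1,f_2)$ is finite over
$k[X_j:j\neq i,d]$ for each $i<d$.

By (\ref{nak}), $(f)=I\cap K$ with $I+K=A$. Thus $K=(f)+K^2$ and
$V(K)=V(f)\setminus V(I)$.

\smallskip
\emph{Step 2. The residual ideal is global over $C$.}
Let $\bK_i$ be the ideal $\phi_i(K)C$, oriented by $\phi_i(f)$. By the choice of
$f$, every $\bK_i$ is small. The image of $K$ in $k[T]$ is the unit ideal, so
$\bK_0$ is global. The ring $C[\lambda]/\psi_i(K)C[\lambda]$ has dimension at
most $\nu+1$. It is obtained from $A/K$ by the base change
$k[X_j:j\neq i,d]\to S$, so it is finite over $S$. Setting $\lambda=0$ and
$\lambda=\ol X_i$ gives $\bK_{i-1}$ and $\bK_i$. By (\ref{hom}) and induction,
$\bK_{d-1}$ is global.

Let $\bI$ be $\ol I$, oriented by $\ol f$. Then $\bI+\bK_{d-1}=[\ol f]$ is
global as well. By hypothesis (2) and (\ref{exchange}), there are a factorial
row $\ol v$ with $\ol v_1$ monic, and a monic row $\ol h$, such that
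$[\ol h]=\bI+[\ol v]$.

\smallskip
\emph{Step 3. Lifting to $A$.}
Lift $\ol v$ to a factorial row $v\in A^n$ with $v_1$ monic, and put $K'=(v)$.
Then $I+K'=A$. Fix a monic $q\in IK'^2$. By (\ref{lift}) we may assume that
$\ol h\equiv\ol v$ modulo $(\ol v)^2$, and that $\ol h_1$ is monic of degree at
least $\deg q$.

Choose a row $h$ with entries in $I$ such that $h\equiv v$ modulo $K'^2$. Its
image in $C$ is congruent to $\ol h$ modulo $\ol I(\ol v)^2$. After changing $h$
modulo $IK'^2$, we may therefore assume that it lifts $\ol h$. Subtracting terms
$cT^jq$ with $c\in J^2$, we also make $h_1$ monic.

The row $h$ generates both $I/I^2$ and $K'/K'^2$. By (\ref{nak}),
$(h)=I\cap K'\cap K''$ with $K''+IK'=A$. As $IK'\subset(h)+J^2A$, we get
$K''+JA=A$. Since $K''$ contains the monic $h_1$, it follows that
$(K''\cap R)+J=R$. Choose $a\in J$ with $1-a\in K''$. Then $h$ generates
$(I\cap K')A_1$, where $A_1=R_{1-a}[T]$.

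\smallskip
\emph{Step 4. Removing $K'$ and $K''$.}
Write $h=vM$ with $M\equiv1$ modulo $K'$. For $i=2,\dots,n$, add the transpose
of $Z(v_1e_i-v_ie_1)$ to the $i$-th column of $M$, where $Z$ is a variable. Both
properties of $M$ are preserved. The determinant is now a polynomial in $Z$ of
degree $n-1$, with leading coefficient $v_1^{n-2}h_1$. Substituting a high power
of $T$ for $Z$, we may assume that $\Delta=\det M$ is monic.

We have $\Delta I+K'=A$, so $1=t+s$ with $t\in\Delta I$ and $s\in K'$. As
$\Delta IK'$ contains a monic polynomial, we can take $s$ monic. Over $A_{st}$,
the matrix $M$ is invertible and $v$ is a factorial unimodular row. So $h$ is
completable over $A_{st}$, by Suslin's theorem. Since $h$ generates $I(A_1)_s$,
(\ref{patch}) gives a projective $A_1$-module $P$ of rank $n$ and a surjection
$\alpha:P\sur IA_1$ which becomes $h$ on inverting $s$.

The module $\ker(\alpha_a)$ is projective over $R_{a(1-a)}[T]$, because
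$a\in I$. It becomes free on inverting the monic polynomial $sh_1$. By the
Affine Horrocks theorem it is free. Applying (\ref{patch}) again, now with
$t=a$, we obtain a projective $A$-module of rank $n$ which maps onto $I$. It is
free by the Quillen--Suslin theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By (\ref{two}) we may assume that $n\geq3$. Write $I=gI_0$, where $g$ is the
greatest common divisor of the elements of $I$. Then $I_0$ is proper and
$\hh(I_0)\geq2$. We have $\mu(I_0)=\mu(I)$ and $\dim(A/I_0)\leq\dim(A/I)$, and
$I/I^2\simeq I_0/gI_0^2$ maps onto $I_0/I_0^2$. As $n\leq2n-3$ and
$n-1\leq2n-4$, the ideal $I_0$ satisfies hypothesis (1) of (\ref{red}). It
satisfies hypothesis (2) by (\ref{fact}). Hence $\mu(I)\leq n$, and the reverse
inequality is clear.
\end{proof}

\begin{remark}\label{normal}
Let $k$ be algebraically closed, $n\geq4$ and $(n-1)!\in k^*$. The proof of
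\cite[7.5]{frs} consists in establishing hypothesis (2) of (\ref{red}) for
normal affine algebras of dimension $n$. So $\mu(I)=n$ also holds when $A/I$ is
a normal domain and $\mu(I/I^2)=\dim(A/I)=n$. On the other hand, (\ref{counter})
shows that hypothesis (2) cannot be dropped from (\ref{red}).
\end{remark}

\section{Applications I: embeddings of affine spaces}\label{app1}

\begin{proof}[Proof of Theorem \ref{epi}]
The module $I/I^2$ is projective of rank $n=d-m$ over $k[Y_1,\dots,Y_m]$, hence
free. By (\ref{two}) we may assume that $n\geq3$. Every unimodular row of length
$n$ over $k[Y_1,\dots,Y_m]$ is then elementary \cite{su2}, so its orbit contains
the factorial row $e_n$. The given inequalities say that $m\leq2n-4$ and
$m\leq2n-3$, respectively. Now apply (\ref{red}).
\end{proof}

Combining (\ref{epi}) with (\ref{two}), we obtain:

\begin{corollary}
For every $d$, every closed embedding $\A^2\subset\A^d$ over an infinite field
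is a complete intersection. Over $\F$, so is every closed embedding
$\A^3\subset\A^d$.
\end{corollary}

\section{Applications II: splitting of projective modules}\label{app2}
We follow the plan of \cite[Section 6]{das}. Theorem \ref{fact} takes the place
of the cancellation theorems used there, and (\ref{straight}) gives the
subtraction step in every characteristic.

\begin{proof}[Proof of Theorem \ref{split}]
Put $n=d-1$. If $P$ has a free summand of rank one, then $\mu(J)=n$ by
\cite[6.1]{das}, which has no hypothesis on $p$ or on the singularities.
Conversely, let $J=(a)$ with $a\in R^n$. Fix a trivialization $\chi$ of
$\wedge^nP$. As $\dim R/J\leq1$, the module $P/JP$ has a basis compatible with
$\chi$. Its image under $\alpha$ is a row $b$ of generators of $J/J^2$. Write
$b=a\delta$ and $a=b\delta'$ in $J/J^2$. At each minimal prime of $J$, the row
$a$ is a minimal set of generators. Hence $\delta\delta'\equiv1$ modulo
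$\sqrt J$, and $\delta\in GL_n(R/J)$.

We first arrange that $\det\delta=1$. By (\ref{gp}), after an elementary change
of $a$, the ring $R'=R/(a_3,\dots,a_n)$ has dimension at most $3$. Let $u$ be an
inverse of $\det\delta$ modulo $J$. By (\ref{fact}), $(u,a_1,a_2)$ is the first
column of a matrix in $SL_3(R')$. Let $\tau$ be its lower right $2\times2$
block, and put $c_j=a_1\tau_{2j}-a_2\tau_{1j}$ for $j=1,2$. Then $(c_1,c_2)$ is
obtained from $(a_1,a_2)$ by a matrix of determinant $\det\tau$. Expansion along
the first row gives $u\det\tau\equiv1$ modulo $(c_1,c_2)$. Hence $c_1,c_2$
generate $JR'$. Lift $\tau$ to $R$ and replace $a_1,a_2$ by the corresponding
lifts of $c_1,c_2$. Now $\det\delta=1$.

\smallskip
\emph{Case 1.} Let $n=2$. We have shown that $\alpha$ sends a basis of $P/JP$
compatible with $\chi$ to the classes of a set of generators of $J$. By
\cite[4.4]{das}, which for $d=3$ holds for all $R$ and $p$, this implies that
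$P$ maps onto $R$.

\smallskip
\emph{Case 2.} Let $n\geq3$. After an elementary change of $a$, the ideal
$L=(a_1,\dots,a_{n-1})$ satisfies $\dim R/L\leq2$. Over affine $\F$-algebras of
dimension at most $2$, projective modules with trivial determinant are free
\cite[2.9]{das}. So $P_{1+L}$ has a basis compatible with $\chi$. Let $f$ be the
row representing $\alpha$ in this basis. We have $SL_n(R/J)=E_n(R/J)$ (see the
proof of \cite[2.3]{das}), so we can change the basis to get $f\equiv a$ modulo
$J^2$. By (\ref{straight}) and Nakayama's lemma, after a further change of basis
we have $(f_1,\dots,f_{n-1})=LR_{1+L}$.

Choose $s\in L$ such that the basis exists, and the last equality holds, over
$R_{1+s}$. Consider the surjections
$$\alpha_s:P_s\sur R_s,\qquad\beta=(f_1,\dots,f_{n-1},1):P_{1+s}\sur R_{1+s}.$$
Over $R_{s(1+s)}$ the row $(f_1,\dots,f_{n-1})$ is unimodular, so
$\beta=\alpha\sigma$ with $\sigma$ elementary. By Quillen's splitting lemma (see
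\cite[2.11]{das}), $\sigma=\sigma_1\sigma_2$ with
$\sigma_1\in\operatorname{Aut}(P_s)$ and
$\sigma_2\in\operatorname{Aut}(P_{1+s})$. The maps $\alpha_s\sigma_1$ and
$\beta\sigma_2^{-1}$ patch to a surjection $P\sur R$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{abh} A. Asok, T. Bachmann and M. J. Hopkins, On $\mathbb P^1$-stabilization in unstable motivic homotopy theory, arXiv:2306.04631.
\bibitem{ahw} A. Asok, M. Hoyois and M. Wendt, Affine representability results in $\A^1$-homotopy theory II, {\it Geom. Topol.} {\bf 22} (2018).
\bibitem{ba} H. Bass, {\it Algebraic $K$-theory}, Benjamin, 1968.
\bibitem{brs1} S. M. Bhatwadekar and Raja Sridharan, Projective generation of curves in polynomial extensions of an affine domain and a question of Nori, {\it Invent. Math.} {\bf 133} (1998).
\bibitem{brs2} S. M. Bhatwadekar and Raja Sridharan, The Euler class group of a Noetherian ring, {\it Compositio Math.} {\bf 122} (2000).
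\bibitem{bk} S. Bloch and K. Kato, $p$-adic \'etale cohomology, {\it Publ. Math. IH\'ES} {\bf 63} (1986).
\bibitem{bo} S. Bloch and A. Ogus, Gersten's conjecture and the homology of schemes, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 7} (1974).
\bibitem{bor} M. Boraty\'nski, A note on set-theoretic complete intersection ideals, {\it J. Algebra} {\bf 54} (1978).
\bibitem{bm} R. Bott and J. Milnor, On the parallelizability of the spheres, {\it Bull. Amer. Math. Soc.} {\bf 64} (1958).
\bibitem{ca} R. Carlier, Milnor--Witt $K$-theory and Witt $K$-theory of a field, arXiv:2306.16985.
\bibitem{das} M. K. Das, On two conjectures of Murthy, arXiv:1710.04281 (our numbering refers to this text). See also: On a conjecture of Murthy, {\it Adv. Math.} {\bf 331} (2018).
\bibitem{dk} A. M. Dhorajia and M. K. Keshari, A note on cancellation of projective modules, {\it J. Pure Appl. Algebra} {\bf 216} (2012).
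\bibitem{fa} J. Fasel, On the number of generators of ideals in polynomial rings, {\it Ann. of Math.} {\bf 184} (2016); erratum, {\bf 186} (2017).
\bibitem{frs} J. Fasel, R. A. Rao and R. G. Swan, On stably free modules over affine algebras, {\it Publ. Math. IH\'ES} {\bf 116} (2012).
\bibitem{gs} M. Gros and N. Suwa, La conjecture de Gersten pour les faisceaux de Hodge--Witt logarithmique, {\it Duke Math. J.} {\bf 57} (1988).
\bibitem{lam} T. Y. Lam, {\it Serre's problem on projective modules}, Springer, 2006.
\bibitem{li} H. Lindel, On the Bass--Quillen conjecture concerning projective modules over polynomial rings, {\it Invent. Math.} {\bf 65} (1981).
\bibitem{m1} S. Mandal, On efficient generation of ideals, {\it Invent. Math.} {\bf 75} (1984).
\bibitem{m2} S. Mandal, Homotopy of sections of projective modules, {\it J. Algebraic Geom.} {\bf 1} (1992).
\bibitem{m3} S. Mandal, An example in complete intersections and an erratum, arXiv:1702.00087.
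\bibitem{mrs} S. Mandal and Raja Sridharan, Euler classes and complete intersections, {\it J. Math. Kyoto Univ.} {\bf 36} (1996).
\bibitem{ms} A. S. Merkurjev and A. A. Suslin, $K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism, {\it Izv. Akad. Nauk SSSR Ser. Mat.} {\bf 46} (1982).
\bibitem{mk1} N. Mohan Kumar, Complete intersections, {\it J. Math. Kyoto Univ.} {\bf 17} (1977).
\bibitem{mk2} N. Mohan Kumar, On two conjectures about polynomial rings, {\it Invent. Math.} {\bf 46} (1978).
\bibitem{mk3} N. Mohan Kumar, Stably free modules, {\it Amer. J. Math.} {\bf 107} (1985).
\bibitem{mo1} F. Morel, Sur les puissances de l'id\'eal fondamental de l'anneau de Witt, {\it Comment. Math. Helv.} {\bf 79} (2004).
\bibitem{mo2} F. Morel, {\it $\A^1$-algebraic topology over a field}, Lecture Notes in Math. 2052, Springer, 2012.
\bibitem{mu1} M. P. Murthy, Complete intersections, in: {\it Conference on Commutative Algebra 1975}, Queen's Papers in Pure and Appl. Math. {\bf 42}.
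\bibitem{mu2} M. P. Murthy, Zero cycles and projective modules, {\it Ann. of Math.} {\bf 140} (1994).
\bibitem{sh} S. Sharma, Unimodular rows over affine algebras over algebraic closure of a finite field, arXiv:2210.05554.
\bibitem{su1} A. A. Suslin, On stably free modules, {\it Math. USSR-Sb.} {\bf 31} (1977).
\bibitem{su2} A. A. Suslin, On the structure of the special linear group over polynomial rings, {\it Math. USSR-Izv.} {\bf 11} (1977).
\bibitem{su3} A. A. Suslin, Cancellation over affine varieties, {\it J. Soviet Math.} {\bf 27} (1984).
\bibitem{sv} A. A. Suslin and L. N. Vaserstein, Serre's problem on projective modules over polynomial rings and algebraic $K$-theory, {\it Izv. Akad. Nauk SSSR Ser. Mat.} {\bf 40} (1976).
\bibitem{vo} T. Vorst, The general linear group of polynomial rings over regular rings, {\it Comm. Algebra} {\bf 9} (1981).
\end{thebibliography}
\end{document}
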